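\documentclass{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Morse}{Morse}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\rank}{rank}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[subsection]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{conjecture}{Conjecture}

\title{Sharp intersection bounds for exact Lagrangians\\ via twisted Whitney moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the least number of transverse intersection points of a closed exact Lagrangian $L$ with its Hamiltonian images in several broad classes. If $L$ is simply connected, $\dim L\geq5$, and $w_2(L)$ is nonzero on a sphere that is contractible in the ambient Liouville domain, this number is exactly $\dim H_*(L;\F_2)$. In particular the homological Arnold inequality for exact Lagrangians is \emph{false} in every odd characteristic. For arbitrary fundamental group, vanishing Maslov class and $\dim L\geq10$, the number is a mod $2$ stable Morse number under the same condition on $w_2$, and it is the stable Morse number if $L$ is relatively Pin.
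\end{abstract}

\section*{Introduction}

Intersection bounds for exact Lagrangians hold unconditionally in characteristic two. In other characteristics they come with a hypothesis on the second Stiefel--Whitney class, which is used to orient moduli spaces, and one might hope that a better Floer theory would remove it. We show that this is impossible. When Floer trajectories have no coherent signs, \emph{their signs can be changed by a Hamiltonian isotopy}, and intersection points can then be cancelled by a Whitney trick modulo two.

Throughout, $L$ is a closed connected exact Lagrangian of dimension $n$ in a Liouville domain $M$, and $\pi=\pi_1(L)$. We write $\nu\geq0$ for the generator of the image of the Maslov class on $\pi_2(M,L)$. We study
\[
I(M,L)=\min\{\#(L\cap\phi(L)) : \phi\text{ Hamiltonian},\ \phi(L)\pitchfork L\}.
\]
This is at most $\Morse(L)$, the least number of critical points of a Morse function on $L$.

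\begin{conjecture}[Arnold's conjecture for exact Lagrangians]
$I(M,L)=\Morse(L)$. In particular $I(M,L)\geq\dim H_*(L;k)$ for every field $k$.
\end{conjecture}

Floer \cite{Floer} proved the inequality for $k=\F_2$. The stable Morse number is a lower bound in cotangent bundles by Laudenbach--Sikorav \cite{LS}, and for spin Lagrangians with vanishing Maslov number by Dimitroglou Rizell--Golovko \cite{DG}. Rabah \cite{Rabah} gives integral bounds for unobstructed Lagrangians. Zapolsky \cite{Zap} defined Floer homology with arbitrary coefficients under the assumption
\begin{equation}\tag{O}\label{O}
w_2(L)\text{ vanishes on the kernel of }\pi_2(L)\to\pi_2(M).
\end{equation}
Rezchikov \cite[Proposition 3]{Rez} proved for every oriented $L$ that $I(M,L)\geq s(L)$. Here $s(L)$ is the least size of an iterated extension of free bimodules quasi-isomorphic to the diagonal bimodule of the $w_2$-twisted, $\Z/2$-graded algebra of chains on $\Omega L$. He left open whether this is optimal, and asked when $s(L)=\Morse(L)$.

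For nondegenerate fixed points on \emph{closed} symplectic manifolds, the Morse and stable Morse bounds were recently disproved \cite{OA1,OA2}. The associated Lagrangians are not exact, and in that setting the Betti number bound does hold over every field \cite{AB,BX}.

For even $\nu\geq 0$ let $H_{[i]}=\bigoplus_{j\equiv i\bmod\nu}H_j(L;\Z)$, and put
\[
\kappa_\nu(L)=\sum_{i\in\Z/\nu}\bigl(\rank H_{[i]}+2\,t(H_{[i]})\bigr),
\]
where $t$ is the least number of generators of the torsion subgroup. This is the Lagrangian form of the count in \cite{BX}. It is at least $\dim H_*(L;k)$ for every field $k$. Our first result is proven in Section \ref{sec:sc}.

\begin{proposition}\label{p:sc}
Let $L$ be simply connected and $n\geq5$.
\begin{enumerate}
\item[(a)] If \eqref{O} fails, then $I(M,L)=\dim H_*(L;\F_2)$.
\item[(b)] If \eqref{O} holds, then $\kappa_\nu(L)\leq I(M,L)\leq\kappa_0(L)=\Morse(L)$. All three numbers agree if $\nu=0$ or $\nu>n-5$.
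\end{enumerate}
\end{proposition}

Every closed manifold of dimension at least $5$ on which $w_2$ is nonzero on a sphere is an exact Lagrangian in a Weinstein domain in which \eqref{O} fails and $\nu=0$ (Lemma \ref{l:ambient}).

\begin{example}
Let $p$ be an odd prime and let $X_p$ be the simply connected spin $5$-manifold with $H_2=(\Z/p)^2$ \cite{Barden}. Let $L$ be the connected sum of the nontrivial $S^3$-bundle over $S^2$ with $r$ copies of $X_p$. In a suitable Weinstein domain, a Hamiltonian image of $L$ meets $L$ transversely in exactly $4$ points, although $\dim H_*(L;\F_p)=4r+4$.
\end{example}

For simply connected non-spin manifolds this settles both questions of \cite{Rez}.

\begin{corollary}\label{c:s}
If $L$ is simply connected and not spin, and $n\geq5$, then $s(L)=\dim H_*(L;\F_2)$. The bound $s(L)$ is attained in some Weinstein domain. It equals $\Morse(L)$ if and only if $\kappa_0(L)=\dim H_*(L;\F_2)$.
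\end{corollary}

We now allow any fundamental group. For $\Lambda=\Z$ or $\F_2$, let $\sigma_\Lambda(L)$ be the least total rank of a finite $\Z$-graded complex of based free $\Lambda[\pi]$-modules that is simple homotopy equivalent to $C_*(\widetilde L;\Lambda)$. The number $\sigma_\Z(L)$ is the stable Morse number \cite{EG,Damian}. We call $L$ \emph{relatively Pin} if $w_2(L)$ extends to $H^2(M;\Z/2)$. The next result is proven in Section \ref{sec:gen}.

\begin{proposition}\label{p:gen}
Let $n\geq10$ and $\nu=0$.
\begin{enumerate}
\item[(a)] If \eqref{O} fails, then $I(M,L)=\sigma_{\F_2}(L)$.
\item[(b)] If $L$ is relatively Pin, then $I(M,L)=\sigma_\Z(L)$.
\end{enumerate}
\end{proposition}

\begin{example}
Part (b) shows that the Laudenbach--Sikorav bound is sharp for every zero section of dimension at least $10$. Let $X$ be a closed oriented $4$-manifold with fundamental group $A_5^m$. Then $\sigma_\Z(X)\leq\chi(X)+8$ by \cite{OA1}, so $L=X\times S^6$ has $\sigma_\Z(L)\leq\chi(L)+16$. Counting critical points of indices $1$ and $9$ gives $\Morse(L)\geq\chi(L)+4d$, where $d$ is the least number of generators of $A_5^m$. Since $d\to\infty$ with $m$, the Morse number bound fails in cotangent bundles.
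\end{example}

The lower bounds we need come from standard Floer theory. Let $\PP$ be the component of the constant paths in the space of paths in $M$ with both ends on $L$. Let $e_0,e_1:\PP\to L$ be the endpoint maps, and put $\tau=e_0^*w_2(L)+e_1^*w_2(L)$.

\begin{proposition}\label{p:low}
If $\nu$ is even and $\tau$ vanishes on $H_2(\PP;\Z)$, then $I(M,L)\geq\kappa_\nu(L)$.
\end{proposition}

This covers the flat $Spin^c$ Lagrangians of Witten's question in \cite{Rez}, since for them $w_2$ is the reduction of a torsion class. Our last result, proven in Section \ref{sec:maslov}, shows that the dependence on $\nu$ is real.

\begin{proposition}\label{p:maslov}
For each $r\geq1$ there is a simply connected spin exact Lagrangian $L$ of dimension $16$ in a Weinstein domain $M$, with $\nu=2$, such that
\[
4r+2\leq I(M,L)\leq4r+6,\qquad \sigma_\Z(L)=\Morse(L)=8r+2 .
\]
\end{proposition}

So neither hypothesis of \cite{DG} can simply be dropped. It also follows that, with the $\Z/2$-grading used in \cite{Rez}, $s(L)$ can be smaller than $\Morse(L)$ for simply connected spin manifolds, contrary to a remark there.

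We outline the construction. Near a clean intersection, a pair of Lagrangians does not remember the Hessian of the function that produced it; this goes back to Po\'zniak \cite{Poz}. We degenerate a Morse function so that its gradient trajectories become arcs of intersection, and use this freedom to reverse their signs. After that the moving Lagrangian is a graph only near the intersection. An $h$-principle extends the graphical region over Whitney discs. Its only obstruction lies in $\Z/2$, and can be removed when \eqref{O} fails. Section \ref{sec:blocks} contains the symplectic moves, Section \ref{sec:whitney} the cancellation, and Section \ref{sec:floer} the lower bounds. Two ideas in Section \ref{sec:shift} have precedents for closed symplectic manifolds. A stabilized Morse function is inserted in a product neighbourhood in \cite{OA1}, and torsion at two primes is combined in \cite{OA2}.

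Apart from the dimension restrictions, our results leave two kinds of cases undetermined.

\textbf{Question}: What is $I(M,L)$ when $\nu\neq0$, outside the cases settled by Proposition \ref{p:sc}? What is it when $\nu=0$, $\pi\neq1$ and \eqref{O} holds, but $L$ is not relatively Pin?

\section{Moving a Lagrangian across a block}\label{sec:blocks}

\subsection{Setup}
Identify a neighbourhood $\U$ of $L$ with an open disc bundle in $T^*L$. After adding an exact form to the Liouville form $\theta$, we may assume that $\theta=p\,dq$ on $\U$. Write $\Gamma_g$ for the graph of $dg$. The symbol $L'$ denotes a Hamiltonian image of $L$, and we keep this name as we move it. We say that $L'$ is \emph{given by $g$ near} a compact set $Z\subset L$ if $dg=0$ on $Z$ and $L'=\Gamma_g$ in a neighbourhood of $Z$ in $M$.

\begin{lemma}\label{l:hess}
Let $L'$ be given by $g$ near $Z$. Suppose that in product coordinates $(w,z)\in W\times\R^j$ on an open subset of $L$,
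\[
g=\beta(w)+\tfrac12\langle A(w)z,z\rangle ,
\]
with $A(w)$ symmetric and invertible. Let $A'$ be another such family, and suppose that the set $Z_0$ of points of $Z$ in the chart lying over the support of $A-A'$ is compact. Define $g'$ near $Z$ by replacing $A$ with $A'$ near $Z_0$. Then there is a Hamiltonian isotopy supported near $Z_0$ and fixing $L$ pointwise, after which $L'$ is given by $g'$ near $Z$.
\end{lemma}
\begin{proof}
The graph $\Gamma_g$ has equations
\[
z=A^{-1}p_z,\qquad p_w=d\beta-\tfrac12\langle d(A^{-1})p_z,p_z\rangle .
\]
The flow of $H=\frac12\langle(A'^{-1}-A^{-1})p_z,p_z\rangle$ preserves $w$ and $p_z$, and at time one it replaces $A$ by $A'$ in these equations. Multiply $H$ by a cutoff equal to $1$ near $Z_0$. The result vanishes to second order along $L$. So its flow fixes $L$ pointwise, and near $Z_0$ it agrees with the flow of $H$.
\end{proof}

\subsection{Replacing the function on a block}

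\begin{definition}
A \emph{cobordism with sides} is a compact manifold with corners $N$ whose boundary consists of a bottom $N^-$, a top $N^+$ and a side $\Sigma\times[-c,c]$. A \emph{block} is such an $N\subset L$, of dimension $n$ and possibly disconnected, together with a function $g$ defined near $N$ such that:
\begin{itemize}
\item $|g|\leq c$ on $N$, and $N^\pm=N\cap g^{-1}(\pm c)$;
\item $g$ is the last coordinate on a bicollar $\Sigma\times(-1,1)\times[-c,c]$ of the side;
\item all critical points of $g$ in $N$ lie in $N^0=N\cap g^{-1}(0)$.
\end{itemize}
The \emph{prism} over a compact set $K$ is $\Pi(K)=\{\lambda\,dg(q):q\in K,\ 0\leq\lambda\leq1\}$. We say that $L'$ is \emph{graphical over} the block if $L'=\Gamma_g$ in a neighbourhood $\mathcal O\subset\U$ of $\Pi(N^0)$.
\end{definition}

For $0<\delta<c$, the set $N_\delta=N\cap\{|g|\leq\delta\}$ is a block, and it is diffeomorphic to $N$ as a cobordism with sides. If $L'$ is given by $g$ near $Z$, it is graphical over every block contained in a small enough neighbourhood of $Z$, because $dg$ is small there.

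\begin{lemma}\label{l:replace}
Let $L'$ be graphical over $(N,g)$ and let $\delta$ be sufficiently small. Let $h:N_\delta\to\R$ be any function equal to $g$ near $\partial N_\delta$. Then there is a Hamiltonian isotopy supported in $\mathcal O$ which replaces the part $\Crit(g|_N)$ of $L\cap L'$ by $\Crit(h)$ and changes no other intersections. Afterwards $L'$ is given by $\eps h$ near $\Crit(h)$, for some $\eps>0$.
\end{lemma}
\begin{proof}
Push the side slightly outwards along the collar to get a block $N_1$ with $\Pi(N_1^0)\subset\mathcal O$. Let $\chi$ be a cutoff function of the collar coordinate, equal to $1$ on $N$ and to $0$ near the side of $N_1$. For $0<\eps<1$ choose $\rho:\R\to\R$ with
\[
\rho(t)=\eps t\ \ (|t|\leq\delta),\qquad \rho(t)=t\ \ (|t|\geq\sqrt\delta),\qquad 0<\rho'\leq1+2\sqrt\delta .
\]
For $0\leq\lambda\leq1$ put $g_\lambda=g+\lambda\chi\cdot(\rho(g)-g)$. Then
\[
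dg_\lambda=\bigl(1-\lambda\chi+\lambda\chi\rho'(g)\bigr)\,dg+\lambda(\rho(g)-g)\,d\chi .
\]
The first coefficient is positive, and $dg,d\chi$ are independent wherever $d\chi\neq0$. So $g_\lambda$ has the same critical points as $g$. It differs from $g$ only where $|g|\leq\sqrt\delta$. There the covectors $dg_\lambda$ approach $\Pi(N_1^0)$ as $\delta\to0$, uniformly in $\eps$ and $\lambda$.

Fix $\delta$ so small that these covectors and the set $N_\delta$ lie in $\mathcal O$. On $N_\delta$ we have $g_1=\eps g$. Continue by interpolating linearly from $\eps g$ to $\eps h$ on $N_\delta$. For small $\eps$ these graphs also lie in $\mathcal O$. Since $L'$ has no other sheet in $\mathcal O$, we have an isotopy of embedded exact Lagrangians, compactly supported in $\mathcal O$. It is generated by a Hamiltonian supported there.
\end{proof}

\subsection{Enlarging a block}
Let $n\geq5$ and let $L'$ be graphical over $(N,g)$. Let $K\subset L\setminus L'$ be a finite disjoint union of embedded arcs and $2$-discs. Assume that $K\cap N=\partial K\subset\Sigma\times\{0\}$, and that $K$ runs along the collar near $\partial K$. Suppose that $g$ has been extended to a thin neighbourhood $V$ of $K$, with $g=0$ and $dg\neq0$ along $K$, so that $j_1=dg$ maps $V$ into $\U$.

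Take a tubular neighbourhood of $K$ in the hypersurface $g^{-1}(0)$, multiply it by $[-\delta,\delta]$, and add it to $N_\delta$. After rounding corners this is a block $\widehat N$, obtained by attaching (handles)$\times[-\delta,\delta]$ to the side of $N_\delta$.

\begin{lemma}\label{l:extend}
Suppose that there is an embedding $j_0:V\to L'$ such that:
\begin{enumerate}
\item[(i)] $j_0=j_1$ near $\partial K$, and $j_0(K\setminus\partial K)$ misses $L\cup\Pi(N^0)$;
\item[(ii)] $dj_0$ and $dj_1$ are homotopic through bundle monomorphisms $TV\to TM$ with Lagrangian image, relative to a neighbourhood of $\partial K$;
\item[(iii)] $j_0^*\theta$ has integral zero over each arc of $K$.
\end{enumerate}
Then there is a Hamiltonian isotopy supported away from $L$ after which $L'$ is graphical over $\widehat N$, provided the handles are thin enough.
\end{lemma}
\begin{proof}
We have $j_1^*\theta=dg$ and $g|_K=0$. By (iii), and because the boundary of a $2$-disc is connected, $j_0^*\theta$ has a primitive equal to $g$ near $\partial K$. The $h$-principle of Appendix \ref{a:h} now joins $j_0$ to $j_1$ through exact Lagrangian immersions $j_t$ which, together with their primitives, are fixed near $\partial K$.

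Composing $j_t$, locally in the source, with small Hamiltonian diffeomorphisms moves any point in any direction. So general position applies to the family $j_t|_K$. The set $L\cup\Pi(N^0)$ is covered by two $n$-dimensional submanifolds, and
\[
2+2+1<2n,\qquad 2+1+n<2n .
\]
Hence we may assume, for all $t$, that $j_t|_K$ is injective and that $j_t(K\setminus\partial K)$ misses $L\cup\Pi(N^0)$. No perturbation is needed near $\partial K$ or at $t=0,1$.

After shrinking $V$, the $j_t$ are embeddings. They are generated by a Hamiltonian which vanishes near $j_t(\partial K)$. Cut it off outside a thin neighbourhood of $j_t(K)$, so that its support misses $L\cup\Pi(N^0)$. After this isotopy $L'$ is still graphical over $N$, and it coincides with $\Gamma_g$ near $j_1(K)$.

The prism $\Pi(K)$ has dimension at most $3$. Its boundary consists of $j_1(K)$, the set $K\subset L\setminus L'$, and a part of $\Pi(N^0)$. So the intersections of $L'$ with $\Pi(K)$ other than $j_1(K)$ form a compact subset of the interior. Since $3+n<2n$, a small Hamiltonian perturbation supported near this subset removes them. Now $L'=\Gamma_g$ near $\Pi(N^0)\cup\Pi(K)$, and this neighbourhood contains $\Pi(\widehat N^0)$ when the handles are thin.
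\end{proof}

\section{A Whitney trick modulo two}\label{sec:whitney}

\subsection{Collapsing a slab}\label{sec:collapse}

A \emph{slab} is an $n$-dimensional cobordism with sides $X\subset L$, carrying a Morse function $f$ of the following kind. The critical points are $y_1,\dots,y_r$ of index $k$, all on one level, and $x_1,\dots,x_r$ of index $k+1$, all on a higher level. We subtract a constant so that $F=f^{-1}(0)$ separates the two groups.

Fix an upward gradient-like field $\xi$, tangent to the side, with $\xi f=1$ near $F$. In Morse charts we have $f=\mathrm{const}-|u|^2+|v|^2$ and $\xi=-u\partial_u+v\partial_v$. Let $S\subset F$ be the union of the descending spheres of the $x_i$, and $B\subset F$ the union of the ascending spheres of the $y_i$. They have dimensions $k$ and $l=n-1-k$, and we assume that they meet transversely.

\begin{definition}
The slab is \emph{trivial mod $2$} if $k,l\geq2$ and, for some lifts of the critical points to $\widetilde L$, its incidence matrix over $\F_2[\pi]$ is the identity.
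\end{definition}

We degenerate $f$ so that the connecting trajectories become critical. Fix a small $\eta>0$. On $\{f>-2\eta\}$, use the flow to extend the charts $(u,v)$ at the $x_i$ over a neighbourhood of their ascending and descending discs. The function $|u|^2|v|^2$ is constant on trajectories. Let $\chi$ be a cutoff function of it, equal to $1$ near these discs, and put
\[
G_+=\chi|v|^2+(1-\chi)e^{f}.
\]
This vanishes to second order on the descending discs of the $x_i$. Elsewhere $G_+>0$ and $\xi G_+>0$. Using the charts at the $y_i$, define similarly $G_-=\chi|u|^2+(1-\chi)e^{-f}$ on $\{f<2\eta\}$. Off the ascending discs of the $y_i$ we have $G_->0$ and $\xi G_-<0$.

Let $\mu$ be a nondecreasing smooth function that vanishes exactly on $(-\infty,-\eta]$ and equals $1$ on $[-\eta/2,\infty)$. Set
\[
g=\mu(f)\,G_+-\mu(-f)\,G_- .
\]
Let $Z$ be the union of the trajectories from the $y_i$ to the $x_j$, the descending discs of the $x_i$ in $\{f\geq\eta\}$, and the ascending discs of the $y_i$ in $\{f\leq-\eta\}$. Every term in the Leibniz expansion of $\xi g$ is nonnegative. It follows that $\xi g>0$ off $Z$, while $g=0$ and $dg=0$ on $Z$.

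Near a point of $S\cap B$, take as coordinates on $F$ the function $a=u\in\R^k$ from the chart at $y_i$ and the function $b=v\in\R^l$ from the chart at $x_j$. In the resulting flow box $(t,a,b)$ we have
\begin{equation}\label{e:box}
f=t,\qquad \xi=\partial_t,\qquad g=e^{2t}|b|^2-e^{-2t}|a|^2 .
\end{equation}

Since $g$ is positive on the top of $X$ and negative on the bottom, a small multiple of $g$ can be interpolated with $f$ near $\partial X$ while keeping $\xi g>0$ there. Use a monotone cutoff function of $f$ near the top and bottom, and then a cutoff constant on trajectories near the side. We call the resulting modification of $f$ the \emph{collapse} of the slab. Its critical set in $X$ is $Z$.

Let $P\subset F$ be a thin plumbing neighbourhood of $S\cup B$, invariant under $O(k)\times O(l)$ in the flow boxes. Let $X_P$ be the closure of the union of the trajectories through $P$. It is obtained from $P\times[-1,1]$ by attaching handles above along $S$ and below along $B$, and its side is $\partial P\times[-1,1]$. These handles are balls, joined through the plumbing squares. So $X_P$ is a regular neighbourhood of the graph formed by the critical points of $f$ and the connecting trajectories.

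For small $\delta$, the set $N=X_P\cap\{|g|\leq\delta\}$ is a block for $g$, and the flow of $\xi$ identifies it with $X_P$. On the ascending and descending manifolds of the critical points, $g$ vanishes only on $Z$. Hence these blocks shrink to $Z$ as $P$ becomes thin and $\delta\to0$.

\subsection{Changing signs}
Orient $S$ and coorient $B$, so that each point of $S\cap B$ has a sign.

\begin{lemma}\label{l:sign}
Let $L'$ be given near $Z$ by the collapse of a slab, and choose any subset of $S\cap B$. After a Hamiltonian isotopy supported in $\U$ and fixing $L$ pointwise, $L'$ is graphical over arbitrarily small blocks $N'\supset Z$ diffeomorphic to $X_{P'}$. Here $P'$ is the plumbing $P$ with the signs of the chosen points reversed. The block $N'$ is a regular neighbourhood of the same graph as $N$.
\end{lemma}
\begin{proof}
Let $\iota\in SO(n-1)$ change the signs of $a_1$ and $b_1$. Choose a path $R(t)$ in $SO(n-1)$ which goes from the identity to $\iota$ within a short interval around $t=0$, and is constant on either side. In the flow box of each chosen point put
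\[
\Phi(t,z)=(t,R(t)z),\quad z=(a,b),\qquad g'=g\circ\Phi,\qquad \xi'=\Phi^*\xi .
\]
Since $\iota$ preserves \eqref{e:box}, these agree with $g$ and $\xi$ outside the short interval. So they extend to a neighbourhood of $Z$. Both $g$ and $g'$ are nondegenerate quadratic forms in $z$, and Lemma \ref{l:hess} moves $L'$ so that it is given by $g'$ near $Z$.

A small block $N$ meets the levels near $F$ only inside the flow boxes, and it is $\iota$-invariant there. Let $N'$ be $\Phi^{-1}(N)$ in the chosen boxes and $N$ elsewhere. This is a block for $g'$. Abstractly, $(N',g',\xi')$ is obtained from $(N,g,\xi)$ by cutting along $N\cap F$ and regluing by $\iota$ at the chosen points.

Let $\chi_0$ be a cutoff supported in the interior of $N'$ and equal to $1$ near $Z$. Since $\xi'f>0$ away from the $x_i$ and $y_i$, the function $g'+\eps\chi_0f$ is Morse for small $\eps>0$. It has exactly these critical points, and $\xi'$ is gradient-like for it.

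Its middle level is the space of trajectories in $N'$, omitting those that leave an $x_i$ or arrive at a $y_i$. The trajectories that meet $\{f\geq0\}$ are parametrized by $P\cap\{g\leq\delta\}\supset S$. Those that meet $\{f\leq0\}$ are parametrized by $P\cap\{g\geq-\delta\}\supset B$. These two sets are glued along $N\cap F$, by $\iota$ at the chosen points and by the identity at the others. Since $\iota$ reverses the orientation of the $a$-space, the result is $P'$. Thus $N'\cong X_{P'}$. The connecting trajectories lie in $\{z=0\}$ and are unchanged.
\end{proof}

\subsection{The cancellation}

\begin{lemma}\label{l:cancel}
Let $n\geq5$ and suppose that \eqref{O} fails. Let $L'$ be obtained from $L$ by a Hamiltonian isotopy supported in $\U$. Suppose that $L\cap L'$ is the disjoint union of $m$ transverse points and finitely many sets $Z$, near each of which $L'$ is given by a positive multiple of the collapse of a slab that is trivial mod $2$. Then $I(M,L)\leq m$.
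\end{lemma}
\begin{proof}
We treat all the sets $Z$ at once. Fix $\zeta\in\pi_2(L)$ which is trivial in $\pi_2(M)$ and has $w_2(\zeta)\neq0$.

\emph{Step 1: signs.} In each slab, set aside one trajectory from $y_i$ to $x_i$ for each $i$. By triviality mod $2$, this can be done so that the other connecting trajectories fall into pairs which have the same endpoints and are homotopic in $L$. Use Lemma \ref{l:sign} to give the members of each pair opposite signs. Rename the resulting data: $(N,g)$ is the disjoint union of the small blocks, and $P$ is the union of their middle levels. We take $N$ so small that $\Gamma_g|_N\subset L'$.

\emph{Step 2: Whitney circles.} Join the two points of each pair by an arc in $S$ and an arc in $B$. As $k,l\geq2$, the resulting loops can be taken disjoint, and disjoint from the other intersection points. Each loop is contractible in $L$, so $P$ is orientable along it.

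Whitney's construction \cite[\S6]{Milnor} gives an annulus running from the loop to a circle $c\subset\partial P$. Its normal bundle splits into bundles of ranks $k-1$ and $l-1$, tangent to $S$ and to $B$ along the respective arcs. The first is trivial because the signs are opposite. The second is then trivial by orientability. Trivializing both frames $c$ in $\partial P$.

Let $\widehat P$ be obtained by attaching $2$-handles to $P$ along these framed circles. The annuli and the cores of the handles form disjoint, correctly framed Whitney discs. So in $\widehat P$ we can isotope $S$ until it meets $B$ only in the points set aside.

\emph{Step 3: discs in $L$.} Regard each $c$ as a circle in the side of $N$, at level zero. The direction of increasing $g$ completes its framing to a framing in $\partial N$. Since $N$ is a regular neighbourhood of a graph and $n\geq5$, removing $N$ and the $m$ points from $L$ does not change $\pi_1$ or $\pi_2$. So $c$ bounds a disc in this complement.

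The obstruction to extending the framing over the disc lies in $\pi_1SO(n-2)=\Z/2$. Adding $\zeta$ to the disc changes it by $w_2(\zeta)$, so we may assume that it vanishes. By general position the discs are embedded and disjoint; call their union $K$. Extend $g$ to a neighbourhood $V$ of $K$ using the last framing direction, with derivative so small that $j_1=dg$ lands in $\U$. The resulting block $\widehat N$ is diffeomorphic to $X_{\widehat P}$.

\emph{Step 4: discs in $L'$.} The inclusion $L'\subset\U$ is a homotopy equivalence. So each disc of $j_1(K)$ is homotopic, relative to its boundary, to a disc in $L'$. As in Step 3, this disc can be taken in the complement of $\Gamma_g|_N$ and the $m$ points, and the obstruction to extending the boundary framing given by $j_1$ lies in $\Z/2$. If it is nonzero, add the sphere in $L'$ that corresponds to $\zeta$. \emph{This removes the obstruction without changing the homotopy class of the disc in $M$.}

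Make these discs embedded and disjoint. Their framed neighbourhoods define an embedding $j_0:V\to L'$ satisfying condition (i) of Lemma \ref{l:extend}, and homotopic to $j_1$ in $M$ relative to a neighbourhood of $\partial K$. The space of linear monomorphisms $\R^n\to\mathbb C^n$ with Lagrangian image retracts onto $U(n)$. Since $\pi_2U(n)=0$, condition (ii) holds. Condition (iii) is vacuous. So we can make $L'$ graphical over $\widehat N$ without changing it near $L$.

\emph{Step 5: conclusion.} By Step 2 and the cancellation theorem \cite[Theorem 5.4]{Milnor}, $X_{\widehat P}$ is a product cobordism relative to its side. So $\widehat N_\delta$ carries a function without critical points that equals $g$ near the boundary. Lemma \ref{l:replace} now removes all the sets $Z$.
\end{proof}

\section{The Floer complex}\label{sec:floer}

\subsection{The complex}

\begin{lemma}\label{l:floer}
Let $\nu$ be even, and let $\Lambda$ be a commutative ring such that $\tau$ maps to zero in $H^2(\PP;\Lambda^\times)$ under $\Z/2=\{\pm1\}\to\Lambda^\times$. If $\phi(L)\pitchfork L$, there is a $\Z/\nu$-graded complex of based free $\Lambda[\pi]$-modules, of rank at most $\#(L\cap\phi(L))$, which is homotopy equivalent to $C_*(\widetilde L;\Lambda)$ with its grading reduced mod $\nu$. If $\nu=0$ and $\Lambda$ is $\Z$ or $\F_2$, the equivalence is simple.
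\end{lemma}
\begin{proof}
Take as generators the Hamiltonian chords in $\PP$. The group $\pi_1\PP$ is generated by $\pi_2(M,L)$ and by loops of constant paths, which have Maslov index zero. So the chords are graded mod $\nu$.

We use the standard orientation theory in the form given in \cite[Appendix]{Rez}; see also \cite[\S11]{Seidel}. Choose Pin structures at the ends of the chords. As $\nu$ is even, each chord $y$ has an orientation line $o(y)$. The orientation line of the linearized operator at a strip $u$ from $x$ to $y$ is $o(x)\otimes o(y)^\vee\otimes\mathfrak p(u)$, compatibly with gluing. Here $\mathfrak p(u)$ is the line of relative Pin structures along the two boundary paths.

The lines $\mathfrak p(u)$ are defined for all paths in $\PP$, are locally constant, and are multiplicative under concatenation. They form the $\Z/2$-gerbe with class $\tau$. A trivialization of $\tau$ over $\Lambda^\times$ therefore gives isomorphisms $\mathfrak p(u)\otimes\Lambda\cong\Lambda$ compatible with homotopy and concatenation. With these, and with coefficients in the local system $e_0^*\Lambda[\pi]$, the usual counts define the differential, the continuation maps and their homotopies.

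For a small Morse function the strips correspond to gradient trajectories \cite{Floer2}, and the Floer signs agree with the Morse signs \cite[\S2]{Rez}. Over the constant paths, our trivialization differs from the canonical one by a rank one local system $\mathcal L$ on $L$. Twisting the whole construction by $e_0^*\mathcal L^{-1}$, we obtain the Morse complex of $\widetilde L$ over $\Lambda$.

Simplicity is due to Sullivan \cite{Sul} and Abouzaid--Kragh \cite{AK}; we recall why the argument applies here. Join the two Hamiltonians by a generic path, each member $H$ of which has finitely many chords. Torsion is additive, so it suffices to treat nondegenerate $H',H''$ close to one such $H$. Their chords cluster near the chords of $H$. Filter both complexes by the action of the nearby chord of $H$.

By Gromov compactness, a strip contributing to a differential, a continuation map or a homotopy either lowers this filtration or stays in a small contractible neighbourhood in $\PP$ of one chord of $H$. So the continuation map is filtered, and its graded pieces are induced from homotopy equivalences over $\Lambda$. These have trivial torsion, because $K_1(\Lambda)$ is generated by $-1$.
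\end{proof}

\subsection{Proof of Proposition \ref{p:low}}
\begin{proof}
Let $\Lambda$ be the ring generated over $\Z$ by the group $G$ of complex roots of unity of $2$-power order. Since $G$ is divisible, $H^2(\PP;G)=\mathrm{Hom}(H_2(\PP;\Z),G)$. So Lemma \ref{l:floer} applies. Augmenting $\Lambda[\pi]\to\Lambda$ gives a complex $C$ of free $\Lambda$-modules with homology $H_{[i]}\otimes\Lambda$.

Let $r_i$ be the rank of the differential into degree $i$. Then $\rank C=\sum_i(\rank H_{[i]}+2r_i)$, so it suffices to show that $r_i\geq t(H_{[i]})$. Choose a prime $p$ at which the torsion of $H_{[i]}$ needs $t(H_{[i]})$ generators, and localize $\Lambda$ at a maximal ideal over $p$. The localization is a valuation ring, being an increasing union of discrete valuation rings. So the saturation of the boundaries in degree $i$ is free of rank $r_i$. It surjects onto the torsion of the localized homology, which needs $t(H_{[i]})$ generators.
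\end{proof}

\section{The simply connected case}\label{sec:sc}

\subsection{The ambient domain}
\begin{lemma}\label{l:ambient}
Let $L$ be a closed manifold with $n\geq5$ on which $w_2$ is nonzero on some sphere. Then $L$ is an exact Lagrangian in a Weinstein domain in which \eqref{O} fails and $\nu=0$.
\end{lemma}
\begin{proof}
Take the sphere to be embedded. Its conormal bundle has rank at least $3$, so it has a unit section. This section is an isotropic sphere in the unit cotangent bundle of $L$. The symplectic normal bundle of this sphere has $c_1=0$, since the contact distribution has a Lagrangian subbundle. So it is trivial, and we can attach a Weinstein $3$-handle along the sphere \cite{Wein}. In the resulting domain $M$ the sphere is contractible, and $\pi_2(M,L)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sc} and Corollary \ref{c:s}}
\begin{proof}[Proof of Proposition \ref{p:sc}]
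(a) The lower bound is Floer's theorem. For the upper bound, choose a handle decomposition with one $0$-handle, one $n$-handle, and all other indices in $[2,n-2]$ (Appendix \ref{a:handles}). Every change of basis over $\F_2$ is a product of elementary matrices, and so is induced by handle slides. We may therefore divide the $k$-handles into three groups $T_k^\downarrow$, $E_k$, $T_k^\uparrow$ such that, mod $2$, the differential maps $T_{k+1}^\downarrow$ identically onto $T_k^\uparrow$ and vanishes on the other groups.

Attach the $k$-handles in the order $T_k^\downarrow,E_k,T_k^\uparrow$. Then $T_k^\uparrow$ and $T_{k+1}^\downarrow$ form a slab that is trivial mod $2$, for $2\leq k\leq n-3$. The groups $E_k$ contain $\dim H_*(L;\F_2)$ handles in all. Collapse the slabs to get a function $g$ on $L$, and apply Lemma \ref{l:cancel} to $L'=\Gamma_{\eps g}$ for small $\eps$.

(b) The upper bound is the theorem of Smale and Barden (Appendix \ref{a:handles}). As $L$ is orientable, $\nu$ is even. Identify $\PP$ with the space of paths in the universal cover $\widetilde M$ with ends on a fixed lift of $L$. For $\alpha\in H_2(\PP;\Z)$, the classes $e_{0*}\alpha$ and $e_{1*}\alpha$ in $H_2(L;\Z)=\pi_2(L)$ have the same image in $H_2(\widetilde M;\Z)=\pi_2(M)$. So \eqref{O} gives $\tau(\alpha)=0$, and Proposition \ref{p:low} applies. Finally, $H_*(L;\Z)$ has torsion only in degrees $2,\dots,n-3$. Hence $\kappa_\nu=\kappa_0$ when $\nu>n-5$.
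\end{proof}

\begin{proof}[Proof of Corollary \ref{c:s}]
Take $M$ from Lemma \ref{l:ambient}. Rezchikov's bound and Proposition \ref{p:sc}(a) give $s(L)\leq I(M,L)=\dim H_*(L;\F_2)$. The twist is trivial mod $2$, so the twisted algebra has an augmentation to $\F_2$. Take the derived tensor product with $\F_2$ over its enveloping algebra. This sends a free bimodule of rank one to $\F_2$. It sends the diagonal bimodule to the bar construction of $C_*(\Omega L;\F_2)$, whose homology is $H_*(L;\F_2)$. Hence $s(L)\geq\dim H_*(L;\F_2)$. The last assertion follows from $\Morse(L)=\kappa_0(L)$.
\end{proof}

\section{Shifting indices}\label{sec:shift}

\subsection{A minimum as a saddle}
Let $Y$ be a compact manifold with boundary, of dimension $n-j$, and attach an outer collar to it. Let $\beta\geq0$ vanish exactly on $Y$ and increase with nonzero derivative along the collar. The small sublevel sets of $\beta+|z|^2$, for $z\in\R^j$, are copies of $Y\times D^j$ with corners rounded.

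\begin{lemma}\label{l:shift}
Suppose that $L'$ is given near $Z=Y\times\{0\}$ by a positive multiple of $\beta+|z|^2$. After a Hamiltonian isotopy supported near $Z$ and fixing $L$ pointwise, $L'$ is graphical over arbitrarily small blocks $N\supset Z$ with
\[
N\cong Y\times D^j,\qquad N^-\cong Y\times S^{j-1},\qquad N^+\cong\partial Y\times D^j .
\]
A handle decomposition of $Y$ gives one of $(N,N^-)$, whose complex is the same but shifted up by $j$.
\end{lemma}
\begin{proof}
By Lemma \ref{l:hess} we may replace the function by $g=\beta-|z|^2$. Take $N=\{|g|\leq\delta,\ \beta|z|^2\leq\delta^2\}$. The handles are the products of the handles of $Y$ with $D^j$.
\end{proof}

\subsection{Proof of Proposition \ref{p:gen}}\label{sec:gen}
\begin{proof}
Put $\Lambda=\F_2$ in case (a) and $\Lambda=\Z$ in case (b). In case (b) we have $\tau=0$, because $e_0$ and $e_1$ are homotopic as maps to $M$. So Lemma \ref{l:floer} gives $I(M,L)\geq\sigma_\Lambda(L)$ in both cases.

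Let $E$ be a complex of rank $\sigma_\Lambda(L)$ that is simple homotopy equivalent to the complex $C$, over $\Lambda[\pi]$, of a handle decomposition of $L$. By Lemma \ref{l:alg} we may assume that $E$ lies in degrees $[0,n]$, and that $C\oplus T\approx E\oplus T'$ with $T,T'$ trivial.

\emph{The middle degrees.} Realize the summands of $T$ in degrees $(k+1,k)$, for $2\leq k\leq n-3$, by cancelling pairs of handles. Realize the changes of basis in degrees $3,\dots,n-3$ by handle slides. In each of these degrees the handles now fall into three groups $T_k^\downarrow,E_k,T_k^\uparrow$. The outer two come from $T'$, whose differential maps $T_{k+1}^\downarrow$ identically onto $T_k^\uparrow$. Attach the groups in this order.

For $3\leq k\leq n-4$, the groups $T_k^\uparrow$ and $T_{k+1}^\downarrow$ form a slab with identity incidence matrix over $\Lambda[\pi]$. If $\Lambda=\Z$, cancel it by the ordinary Whitney trick. If $\Lambda=\F_2$, collapse it. This leaves $\rank E_k$ nondegenerate critical points for each $3\leq k\leq n-3$, and two end pieces.

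\emph{The lower end.} This is the union $W$ of the handles of index at most $2$ with $T_3^\downarrow$. It has fundamental group $\pi$. Up to the summands of $T$ that we did not realize, its complex is the subcomplex of $C\oplus T$ corresponding to $E_{\leq2}\oplus T'_{\leq2}\oplus T_3^\downarrow$. So it is simple homotopy equivalent to $E_{\leq2}$.

By Lemma \ref{l:thick}, $W\cong Y\times D^3$, where $Y$ has the same handles as $W$. Choose our function $f$ on $L$ to be $\beta+|z|^2$ on $W$. Choose it in the same way, upside down, on the upper end. Start from $L'=\Gamma_{\eps f}$.

Apply Lemma \ref{l:shift} with $j=3$. The resulting block has handles of indices $3,\dots,6$, and its complex is simple homotopy equivalent to $E_{\leq2}$ shifted by $3$. Apply Lemma \ref{l:alg} again. The trivial complexes now lie in degrees $[3,7]\subset[3,n-3]$, and all levels of the block have fundamental group $\pi$. So \emph{all} the stabilizations and changes of basis can be realized by handles.

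As before, cancel or collapse the resulting slabs. This gives a function $h$ on the block whose critical set consists of $\rank E_{\leq2}$ nondegenerate points and, if $\Lambda=\F_2$, the critical sets of collapsed slabs that are trivial mod $2$. Insert $h$ using Lemma \ref{l:replace}.

\emph{The upper end.} This consists of $T_{n-3}^\uparrow$ and the handles of index at least $n-2$. Its complex is simple homotopy equivalent to $E_{\geq n-2}$. Turning it upside down replaces this complex by its dual, with respect to the involution $\gamma\mapsto(-1)^{w_1(\gamma)}\gamma^{-1}$ of $\Lambda[\pi]$. Duality preserves ranks and simple equivalences, so the same argument applies.

We now have exactly $\rank E$ transverse intersection points. If $\Lambda=\Z$ there are no other intersections. If $\Lambda=\F_2$, the others come from collapsed slabs that are trivial mod $2$. All the isotopies so far were supported in $\U$, so Lemma \ref{l:cancel} removes them.
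\end{proof}

\subsection{Proof of Proposition \ref{p:maslov}}\label{sec:maslov}
\begin{proof}
Let $Y_1\subset\R^{11}$ and $Y_2\subset\R^{13}$ be regular neighbourhoods of wedges of $r$ copies of $S^2\cup_3e^3$ and of $S^4\cup_5e^5$ respectively, with one handle for each cell. Put $j_1=5$ and $j_2=3$. Let $L$ be the connected sum of the doubles of $Y_1\times D^{j_1}$ and $Y_2\times D^{j_2}$. It is simply connected and stably parallelizable. Apart from $H_0$ and $H_{16}$, its nonzero homology groups are
\[
H_2=H_{13}=(\Z/3)^r,\qquad H_4=H_{11}=(\Z/5)^r .
\]
So $\kappa_0(L)=8r+2$ and $\kappa_2(L)=4r+2$. Also $\kappa_0\leq\sigma_\Z\leq\Morse=\kappa_0$.

Attach a Weinstein $2$-handle to the disc cotangent bundle of $L$ along a small isotropic unknot. Choose its framing so that the new $2$-sphere has $c_1=1$. The resulting $M$ is simply connected and has $\nu=2$. Proposition \ref{p:sc}(b) gives the lower bound.

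Choose a function $f$ on $L$ with the following critical sets: minimal sets $Y_1,Y_2$ on one level, of the form in Lemma \ref{l:shift}; two such maximal sets on another level; and two nondegenerate points, of indices $1$ and $15$. Start from $L'=\Gamma_{\eps f}$ and apply Lemma \ref{l:shift} to both minimal sets. We get two blocks, with handles of indices $5,7,8$ and $3,7,8$. Their incidence matrices from degree $8$ to degree $7$ are $3\,\mathrm{Id}_r$ and $5\,\mathrm{Id}_r$.

Join the sides of the two blocks by an arc $K$ in $L\setminus L'$, and extend $g$ along it. We check the hypotheses of Lemma \ref{l:extend}; the embeddings denoted $j_0,j_1$ there will be called $J_0,J_1$ here.

(i) Orient $L'$ by its isotopy from $L$. The flow in Lemma \ref{l:hess} preserves $w$ and $p_z$, and $z=A^{-1}p_z$ on the graph. So over the $i$-th block the projection $L'\to L$ now has orientation sign $(-1)^{j_i}$. Both signs are $-1$. Hence the germ of $J_1=dg$ near $\partial K$ extends to an embedding $J_0$ along an arc in $L'$. By general position this arc misses the graphs over the blocks and the other intersections.

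(ii) The two arcs are homotopic in $M$. The obstruction to lifting a given homotopy to Lagrangian monomorphisms lies in $\pi_1U(n)=\Z$. Changing the homotopy by the sphere with $c_1=1$ changes it by $\pm1$, so it can be made zero.

(iii) The primitive $\eps f$ of $\theta|_{L'}$ had the same value on $Y_1$ and $Y_2$. These values have not changed, since our Hamiltonians vanish to second order along $L$. Over the blocks the primitive is this common value plus $g$, and $g=0$ on $\partial K$.

So $L'$ can be made graphical over a single connected block with simply connected levels. Its incidence matrix $\mathrm{diag}(3\,\mathrm{Id}_r,5\,\mathrm{Id}_r)$ has Smith form $\mathrm{diag}(\mathrm{Id}_r,15\,\mathrm{Id}_r)$. Handle slides and the ordinary Whitney trick leave $2r+2$ critical points, which we insert by Lemma \ref{l:replace}. Do the same at the maximal sets; the two arcs are treated together, in one application of Lemma \ref{l:extend}. The total is $2(2r+2)+2=4r+6$.
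\end{proof}

\section{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{The $h$-principle}\label{a:h}
We use the relative one-parameter $h$-principle for Legendrian immersions into the contactization of $M$; see \cite[\S3.4.2]{Gromov} and \cite[Chapter 16]{EM}. It can be stated as follows. Let $V$ be an $n$-manifold and $V_0\subset V$ a compact submanifold. Consider pairs $(j,a)$, where $j:V\to\operatorname{int}M$ is an immersion and $j^*\theta=da$. Suppose that two such pairs agree near $V_0$, and that $dj_0$ and $dj_1$ are homotopic through monomorphisms with Lagrangian image, relative to a neighbourhood of $V_0$. Then the two pairs are joined by a path of such pairs that is fixed near $V_0$.

\subsection{Handles}\label{a:handles}
We use the following facts from \cite{Milnor} and \cite[Chapter 5]{Wall}. They apply to cobordisms with sides, since all the moves take place in the interior.
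\begin{itemize}
\item Cancelling pairs can be created, and handles of equal index can be attached in any order.
\item Suppose $2\leq k\leq n-2$, and the level below the $k$-handles is connected and carries $\pi$. Then slides realize all elementary changes of basis in degree $k$ over $\Z[\pi]$.
\item Suppose $3\leq k\leq n-4$. A slab whose middle level has fundamental group $\pi$ and whose incidence matrix over $\Z[\pi]$ is the identity is a product.
\item A closed simply connected manifold with $n\geq5$ has a decomposition with one $0$-handle, one $n$-handle, and no handles of index $1$ or $n-1$.
\end{itemize}
For such a manifold, $\Morse(L)=\kappa_0(L)$. This is due to Smale \cite{Smale} for $n\geq6$ and to Barden \cite{Barden} for $n=5$.

\begin{lemma}\label{l:thick}
An $n$-dimensional handlebody with $n\geq10$ and handles of index at most $3$ is of the form $Y\times D^3$, where $Y$ has handles of the same indices and the same handle complex.
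\end{lemma}
\begin{proof}
Suppose inductively that an $i$-handle, $i\leq3$, is attached to $Y\times D^3$. The inclusions of $\partial Y$ and of $\partial(Y\times D^3)$ into $Y\times D^3$ are both $3$-connected. So the attaching sphere is homotopic, and by general position isotopic, to an embedded sphere in $\partial Y$. Its framing is homotopic to the stabilization of a framing in $\partial Y$, because $O(n-i)/O(n-3-i)$ is $(i-1)$-connected.
\end{proof}

\subsection{Based complexes}
All complexes here are finite complexes of based free $\Lambda[\pi]$-modules, with $\Lambda=\Z$ or $\F_2$. A complex is \emph{trivial} if it is a sum of shifts of $\Lambda[\pi]\xrightarrow{1}\Lambda[\pi]$. We write $\approx$ for an isomorphism which in each degree is a product of elementary matrices, permutations, and multiplications of basis vectors by elements of $\pm\pi$. The following is standard \cite[\S\S14--15]{Cohen}; we include the proof to keep track of degrees.

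\begin{lemma}\label{l:alg}
Let $C$ and $E$ be simple homotopy equivalent, with $C$ in degrees $[a,b]$ and $b>a$. Then $E$ is simple homotopy equivalent to a complex of the same rank in degrees $[a,b]$. If $E$ lies in these degrees, then $C\oplus T\approx E\oplus T'$ for trivial complexes $T,T'$ in degrees $[a,b+1]$.
\end{lemma}
\begin{proof}
Let $Q$ have lowest degree $d$, and suppose that $\partial:Q_{d+1}\to Q_d$ has a section $e$. Form $Q'$ by moving $Q_d$ to degree $d+2$, with differential $e$. The automorphism $(x,y)\mapsto(x-e\partial x+ey,\partial x)$ of $Q_{d+1}\oplus Q_d$ is a product of block triangular matrices and a sign. It gives $Q\oplus T\approx Q'\oplus T'$ with $T,T'$ trivial in degrees $[d,d+2]$. This folding operation and its dual prove the first assertion.

Let $\varphi:C\to E$ be a simple equivalence, and let $Q$ be its cone, which lies in degrees $[a,b+1]$. Block triangular changes of basis identify the mapping cylinder of $\varphi$ with the sum of $E$ and a trivial complex. Since $Q$ is contractible, they also identify it with $C\oplus Q$. Fold $Q$ into degrees $b$ and $b+1$. Its differential is then an invertible matrix with trivial torsion. After stabilization, this matrix is a product of the allowed kind.
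\end{proof}

\end{document}
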